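\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\hX}{\widehat X}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=2pt}

\title{A short proof of log bend and break}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $D$ be an effective divisor on a smooth projective variety $X$, and let
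$C\not\subset D$ be a curve with $(K_X+D)\cdot C<0$. We give a short proof that
a general point of $C$ lies on a rational curve meeting $D$ at most once. For
complex simple normal crossings pairs, this is a theorem of Chen and Tseng,
conjectured by Keel and McKernan. Our proof cuts down a family of jets by
divisors, keeping track of a single height, and finishes with Gauss's lemma.
It needs no hypothesis on the singularities of $D$ or on the characteristic.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The ground field $\Bbbk$ is algebraically closed, of any characteristic.
Varieties are integral, and points are closed points.

Fix a smooth projective variety $X$ and an effective divisor $D$ on $X$,
possibly zero. The support of $D$ is also denoted by $D$.

\subsection{Log bend and break}
Our aim is a short proof of the following statement.

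\begin{theorem}\label{thm:main}
Suppose that an integral complete curve $C\subset X$ satisfies
\[
 C\not\subset D,\qquad (K_X+D)\cdot C<0.
\]
Then every point of some dense open subset $C^\circ\subset C\setminus D$ lies on
a rational curve $R\not\subset D$ whose normalization $\nu:\PP^1\to R$ has
\[
 \#\Supp(\nu^*D)\leq1.
\]
\end{theorem}

For $\Bbbk=\mathbb C$ and $D$ reduced with simple normal crossings, this was
conjectured by Keel--McKernan \cite[Conjecture~1.11]{KM} and proved by
Chen--Tseng \cite[Theorem~1.1]{CT}. Xu \cite{Xu} has since used it to find free
rational curves in the smooth locus of a klt Fano variety.

The proof in \cite{CT} is the only one we know in arbitrary dimension. It
extends the proof by Guo--Xie \cite{GX} of the Miyaoka--Mori criterion
\cite{MM}. It encodes the components of $D$ in a smooth family, and computes
intersection numbers on the weighted projective bundle of jets of that family
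by asymptotic Riemann--Roch. Kleiman's theorem yields a negative curve of jets,
and a valuation argument lifts this curve to a jet parametrized by a positive
line bundle. The jet extends to a rational map on a ruled surface, and the
pullback of $D$ is then analyzed on a resolution of this map.

We also use jets, but we replace these steps by one Chern class identity and
two elementary lemmas. Here is the plan.

\medskip\noindent{\it From canonical degree to a negative height}

The nonconstant $k$-jets of a cone over $X$, based along a cover of $C$, are
parametrized by a closed subset of an ordinary projective bundle. A component
$Y$ of this set has a height, which after division by the degree of the cover is
\[
 (K_X\cdot C)\,h_k,\qquad h_k=1+\tfrac12+\cdots+\tfrac1k.
\]

\medskip\noindent{\it From a negative height to affine lines}

An equation of weight $j$ with values in a line bundle $M$ can be imposed on
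$Y$ while raising the height by at most $\deg M/j$. We call this its cost. As
long as the height stays negative, solutions continue to exist. In the same
normalization, we impose three kinds of equations.
\begin{enumerate}
\item The equation of $D$ is constant along the jet. This costs
$(D\cdot C)\,h_k$.
\item The jet is a polynomial of degree at most $k/\Delta$, where $\Delta$
bounds the degrees of the equations of $X$. The cost is bounded independently
of $k$.
\item The coordinate polynomials have no common factor. By Gauss's lemma, this
costs nothing.
\end{enumerate}
The total is $((K_X+D)\cdot C)\,h_k+O(1)$, which is negative for large $k$. A
general remaining jet is then a nonconstant map $\A^1\to X\setminus D$.

\subsection{Sources of the argument}
Three ideas are taken from \cite{GX}: based jets of a twisted cone, the
intersection formula containing $h_k$, and the remark that a jet of small degree
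satisfies the equations of $X$ exactly. The factor $h_k$ goes back to
Green--Griffiths \cite{GG} and Demailly \cite{Dem}. Guo and Xie also deduce
their formula from a vanishing top Chern class, after two degenerations which
we avoid. They use a power map to compute the degree of one fiber. We use it
globally, after taking roots of line bundles on a cover as in \cite{BG}.

The idea of adding a frame for the boundary and keeping its equation constant
along the jet is due to Chen--Tseng \cite{CT}. Since we impose this condition by
cutting, it need not define a smooth family, and normal crossings play no role.
Lemma~\ref{lem:gauss} takes the place of their ruled-surface argument, which
also appears in \cite[Lemma~2.1]{CT2}. The inductive step of
Lemma~\ref{lem:cut} is the familiar B\'ezout inequality for heights, here over
a function field; compare \cite{BGS}. Our contribution is to let this one
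inequality handle (i), (ii) and (iii) together.

No result of these papers is assumed. Section~\ref{sec:height} contains the two
lemmas, Section~\ref{sec:jets} constructs $Y$, and Section~\ref{sec:lines}
proves Theorem~\ref{thm:main} and bounds the degree of $R$.

\section{Heights of varieties over a curve}\label{sec:height}

In this section, $B$ is any smooth projective connected curve. A
\emph{polarized $B$-variety} is a projective variety $Y$ with a surjective
morphism $\pi:Y\to B$ and a line bundle $\cO_Y(1)$ that is ample on the fibers
of $\pi$. For a vector bundle $M$ on $B$, we write
$M(j)=\pi^*M\otimes\cO_Y(j)$. Let $H=c_1(\cO_Y(1))$, and let $F$ be the
numerical class of a fiber, so that $F^2=0$. With $m=\dim Y$, the \emph{height}
of $Y$ is
\[
 \hgt(Y)=\frac{H^m}{H^{m-1}\cdot F}.
\]
The denominator is positive. A variety that dominates $B$ and has a finite
morphism to $Y$, not necessarily surjective, is polarized by the pullback of
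$\cO_Y(1)$. Normalization does not change the height.

\subsection{Imposing equations}
Let $M$ be a line bundle on $B$ with $\deg M\geq0$, and let $j\geq1$. The
\emph{cost} of a section of $M(j)$ is the number $\deg M/j\geq0$.

\begin{lemma}[Cutting]\label{lem:cut}
Let $Y$ be a polarized $B$-variety with a finite list of such sections, of total
cost $c_{\mathrm{tot}}$. If
\[
 \hgt(Y)+c_{\mathrm{tot}}<0,
\]
then there is a finite morphism $Z\to Y$ from a normal variety $Z$ dominating
$B$ such that:
\begin{enumerate}
\item every section on the list pulls back to zero on $Z$;
\item $H^0(Z,\cO_Z(j))=0$ for all $j\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $m=\dim Y$. Normalize $Y$, and delete from the list the
sections that vanish identically. This preserves the hypothesis. If the list is
now empty, then either $Z=Y$ works, or some $\cO_Y(j)$ with $j\geq1$ has a
nonzero section, which we add to the list at cost $0$.

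We may therefore assume that the list contains a nonzero section $\sigma$ of
some $M(j)$. Let $c$ be its cost, and put $\eta=\hgt(Y)+c<0$. The zero divisor
$\Sigma$ of $\sigma$ is numerically equivalent to $j(H+cF)$, so
\[
 H^{m-1}\cdot\Sigma=j\eta\,H^{m-1}\cdot F<0.
\]
In particular $\Sigma\neq0$. Also $m\geq2$, since an effective divisor on a
curve has nonnegative degree. As $H^{m-2}\cdot F\cdot\Sigma=jH^{m-1}\cdot F$, we
have $H^{m-1}\cdot\Sigma=\eta\,H^{m-2}\cdot F\cdot\Sigma$. Hence some component
$Y'$ of $\Sigma$ satisfies
\[
 H^{m-1}\cdot Y'\leq\eta\,H^{m-2}\cdot F\cdot Y'.
\]
If $Y'$ lay in a fiber, the left side would be positive and the right side zero.
Thus $Y'$ dominates $B$, and $\hgt(Y')\leq\eta=\hgt(Y)+c$. The section $\sigma$
vanishes on $Y'$, and the induction hypothesis applies to $Y'$ with the
restrictions of the other sections.
\end{proof}

\subsection{Common roots}
A \emph{graded polynomial} on a polarized $B$-variety $Z$, with values in a
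vector bundle $M$ on $B$, is an expression
\[
 p(t)=p_0+p_1t+\cdots+p_kt^k,\qquad p_j\in H^0(Z,M(j)).
\]
Local trivializations of $M$ and $\cO_Z(1)$ turn it into a tuple of ordinary
polynomials. Multiplying the generator of $\cO_Z(1)$ by a unit $u$ replaces
$p(t)$ by $p(t/u)$. So $p(t)$ can be evaluated at any point of $Z$, up to a
rescaling of $t$.

\begin{lemma}[No common root]\label{lem:gauss}
Let $Z$ be a normal polarized $B$-variety with $H^0(Z,\cO_Z(j))=0$ for all
$j\geq1$. Let $w_0(t),\ldots,w_\ell(t)$ be graded polynomials with values in a
line bundle, whose constant terms have no common zero on $Z$. Then at every
point of a dense open subset of $Z$, the $w_i(t)$ have no common root in
$\Bbbk$.
\end{lemma}

\begin{proof}
Let $K$ be the function field of $Z$, and let $k$ bound the degrees of the
$w_i(t)$. Trivialize the line bundles near a point $\zeta\in Z$. Some $w_i(0)$
is a unit at $\zeta$, so the greatest common divisor of
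$w_0(t),\ldots,w_\ell(t)$ in $K[t]$ can be normalized as
\[
 g(t)=1+g_1t+g_2t^2+\cdots=\prod_\alpha(1-\lambda_\alpha t),
 \qquad \lambda_\alpha\in\overline K^{\,\times}.
\]
For this $i$, each $\lambda_\alpha$ is a root of the monic polynomial
$t^kw_i(1/t)/w_i(0)\in\cO_{Z,\zeta}[t]$. The coefficients $g_j\in K$ are
therefore integral over $\cO_{Z,\zeta}$, and lie in $\cO_{Z,\zeta}$ by
normality.

A change of trivializations multiplies the $w_i(t)$ by a unit and replaces $t$
by $t/u$ as above. It thus replaces $g(t)$ by $g(t/u)$. Hence each $g_j$ is a
global section of $\cO_Z(j)$, and so $g(t)=1$. Write $\sum_iq_i(t)w_i(t)=1$ with
$q_i(t)\in K[t]$. This identity can be evaluated on the dense open set where the
coefficients of the $q_i(t)$ are regular and our trivializations are defined.
\end{proof}

\section{Jets of a twisted cone}\label{sec:jets}

Fix an integer $k\geq1$. We now construct a family of $k$-jets along the curve
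$C$ of Theorem~\ref{thm:main} and compute its height.

\subsection{The cone and its tangent bundle}\label{sec:cone}
Choose a very ample line bundle $\cO_X(1)$ such that $\cO_X(1)(-D)$ is globally
generated. Let $w_0,\ldots,w_\ell$ be a basis of sections of $\cO_X(1)(-D)$, and
let $d$ be the canonical section of $\cO_X(D)$. Complete the products
\begin{equation}\label{eq:zdw}
 z_i=d\,w_i,\qquad 0\leq i\leq\ell,
\end{equation}
to a basis $z_0,\ldots,z_N$ of $H^0(X,\cO_X(1))$. The $z_i$ embed $X$ in
$\PP^N$, and $z_0,\ldots,z_\ell$ vanish on $D$. Together, the $z_i$ and the
$w_i$ embed $X$ in $\PP^N\times\PP^\ell$. These choices do not depend on $k$.

Take any extension of degree $k!$ of the function field of $C$. Let $B$ be its
smooth projective model, and let $f:B\to C\subset X$ be the induced map. A line
bundle pulled back by $f$ has degree divisible by $k!$. Since
$\operatorname{Pic}^0(B)$ is divisible, it has a $j$-th root for every
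$j\leq k$. Put
\[
 A=f^*\cO_X(1),\qquad M=f^*\cO_X(D),\qquad
 V=A^{\oplus(N+1)}\oplus(A\otimes M^{-1})^{\oplus(\ell+1)}.
\]
In the total space of $V$, consider the locally closed subvariety
\[
 \hX=\bigl\{(z,w)\ \big|\ z\neq0,\ w\neq0,\
 ([z],[w])\in X\subset\PP^N\times\PP^\ell\bigr\}.
\]
It is a $\Gm^2$-torsor over $X\times B$. Hence $\hX\to B$ is smooth of relative
dimension $r=\dim X+2$. It has the section
$s=(f^*z_0,\ldots,f^*z_N,f^*w_0,\ldots,f^*w_\ell)$. The bundle
$E=s^*T_{\hX/B}$ is a subbundle of $V$ of rank $r$, and is an extension of
$f^*T_X$ by $\cO_B^{\oplus2}$. Therefore
\begin{equation}\label{eq:degE}
 \deg E=-k!\,(K_X\cdot C).
\end{equation}

\subsection{The family of jets and its height}
A \emph{$k$-jet} of a variety is a morphism to it from
$\Spec\Bbbk[t]/(t^{k+1})$.

\begin{proposition}[A complete family of jets]\label{prop:jets}
There are a polarized $B$-variety $Y$ and a graded polynomial
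$x(t)=s+x_1t+\cdots+x_kt^k$ on $Y$, with values in $V$, such that:
\begin{enumerate}
\item at every point of $Y$, lying over $b\in B$, the reduction of $x(t)$ modulo
$t^{k+1}$ is a nonconstant $k$-jet of the fiber $\hX_b$;
\item $\hgt(Y)=k!\,(K_X\cdot C)\,h_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Construction.}
Write $V=\bigoplus_iV_i$ for the above decomposition into line bundles. For
$1\leq j\leq k$, choose line bundles $L_{ij}$ and isomorphisms
$L_{ij}^{\otimes j}\simeq V_i$. Let $P\to B$ be the projective bundle of lines
in $\bigoplus_{i,j}L_{ij}$. Its homogeneous coordinates are sections $y_{ij}$ of
$L_{ij}(1)$ with no common zero. Define $x(t)$ on $P$ by
\[
 x_j=\bigl(y_{ij}^{\,j}\bigr)_i\in H^0(P,V(j)).
\]
It is nonconstant at every point. Let $J\subset P$ be the locus where $x(t)$ is
a $k$-jet of the fiber of $\hX$. This is the closed set where
$G(x(t))\equiv0\pmod{t^{k+1}}$ for all bihomogeneous equations $G$ of $X$ in
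$\PP^N\times\PP^\ell$.

Since $\hX_b$ is smooth of dimension $r$, its $k$-jets based at $s(b)$ form a
closed subvariety of $V_b^{\oplus k}$ isomorphic to $\A^{rk}$. The affine cone
over $J_b$ is the preimage of this subvariety under the finite surjective map
$(y_{ij})\mapsto(y_{ij}^{\,j})$. So $\dim J_b=rk-1$ for every $b$. Consequently,
$J$ has an irreducible component $Y$ of dimension $m=rk$ that dominates $B$.
With its reduced structure, $Y$ satisfies (i).

\smallskip\noindent\emph{The height.}
Consider the reduced closed subsets
\[
 Y_j=\{x_1=\cdots=x_j=0\}\subset Y,\qquad
 Y=Y_0\supset Y_1\supset\cdots\supset Y_k=\varnothing.
\]
At a point of $Y_{j-1}$ over $b$, the coefficient of $t^j$ in $G(x(t))$ is the
derivative of $G$ at $s(b)$ in the direction $x_j$. So $x_j$ lies in the tangent
space $E_b$. Thus $x_j$ restricts to a section of $E(j)$ on $Y_{j-1}$, with zero
set $Y_j$.

The top Chern class of a vector bundle on a variety is represented by a cycle on
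the zero set of any section, whatever the dimension of that set
\cite[Proposition~14.1(a)]{Ful}. Hence $c_r(E(j))$ takes a cycle supported on
$Y_{j-1}$ to the class of a cycle supported on $Y_j$. Moreover,
$c_r(E(j))=(jH)^r+(\deg E)(jH)^{r-1}F$ numerically, because $E$ comes from a
curve. Since $Y_k$ is empty and $F^2=0$, we obtain on $Y$
\[
 0=\prod_{j=1}^kc_r(E(j))
  =(k!)^r\bigl(H^m+h_k(\deg E)\,H^{m-1}\cdot F\bigr).
\]
So $\hgt(Y)=-h_k\deg E$, and (ii) follows from \eqref{eq:degE}.
\end{proof}

\section{From finite jets to affine lines}\label{sec:lines}

We keep the embedding $X\subset\PP^N$ of Section~\ref{sec:cone}. Choose an
integer $\Delta\geq1$ such that $X$ is cut out by forms of degree at most
$\Delta$, and set
\[
 a=\cO_X(1)\cdot C>0,\qquad \delta=-(K_X+D)\cdot C>0.
\]
As the harmonic series diverges, there is an integer $e\geq1$ such that
$k=\Delta e$ satisfies
\begin{equation}\label{eq:k}
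 \delta h_k>(N+1)\,a\log\Delta.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}
Apply Proposition~\ref{prop:jets} with this $k$, and write the components of
$x(t)$ as $z_0(t),\ldots,z_N(t),w_0(t),\ldots,w_\ell(t)$.

\smallskip\noindent\emph{Step 1: expand the equation of $D$.}
By \eqref{eq:zdw}, the equations $z_iw_{i'}=z_{i'}w_i$ hold on $\hX$ for
$i,i'\leq\ell$. As $Y$ is reduced, it follows that
$z_i(t)w_{i'}(t)\equiv z_{i'}(t)w_i(t)\pmod{t^{k+1}}$ on $Y$. The constant terms
$w_i(0)=f^*w_i$ have no common zero, and $w_i(t)$ is invertible modulo $t^{k+1}$
wherever $w_i(0)\neq0$. The quotients $z_i(t)/w_i(t)$ modulo $t^{k+1}$ therefore
glue to a graded polynomial with values in $M$ and constant term $f^*d$. In
other words, there are sections $d_j\in H^0(Y,M(j))$ with
\begin{equation}\label{eq:expand}
 z_i(t)\equiv(f^*d+d_1t+\cdots+d_kt^k)\,w_i(t)\pmod{t^{k+1}},
 \qquad 0\leq i\leq\ell.
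\end{equation}

\smallskip\noindent\emph{Step 2: cut down the family.}
We have $\deg A=k!\,a>0$, and $\deg M=k!\,(D\cdot C)\geq0$ because
$C\not\subset D$. Form a list from the following sections.
\begin{enumerate}
\item The sections $d_1,\ldots,d_k$. Their total cost is $k!\,(D\cdot C)\,h_k$.
\item The coefficients of $t^j$ in $z_0(t),\ldots,z_N(t)$, for $e<j\leq k$.
Their total cost is $k!\,(N+1)\,a\,(h_k-h_e)$.
\end{enumerate}
Since $h_k-h_e\leq\log(k/e)=\log\Delta$, Proposition~\ref{prop:jets}(ii) and
\eqref{eq:k} give
\[
 \hgt(Y)+c_{\mathrm{tot}}\leq k!\,\bigl(-\delta h_k+(N+1)\,a\log\Delta\bigr)<0.
\]
Let $Z\to Y$ be given by Lemma~\ref{lem:cut}. On $Z$, every $z_i(t)$ has degree
at most $e$, and
\begin{equation}\label{eq:exact}
 z_i(t)=(f^*d)\,w_i(t),\qquad 0\leq i\leq\ell.
\end{equation}
Indeed, the two sides are congruent by \eqref{eq:expand} and have degree at most
$k$. By Lemma~\ref{lem:gauss}, there is a dense open subset $Z^\circ\subset Z$
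at whose points the $w_i(t)$ have no common root. Since $Z$ dominates $B$ and
$C\not\subset D$, we may also assume that $f^*d$ vanishes nowhere on $Z^\circ$.

\smallskip\noindent\emph{Step 3: read off an affine line.}
Evaluate all the polynomials at a point of $Z^\circ$, lying over $b\in B$. Let
$G$ be a form of degree at most $\Delta$ vanishing on $X\subset\PP^N$. The
polynomial $G(z_0(t),\ldots,z_N(t))$ has degree at most $\Delta e=k$, and it is
divisible by $t^{k+1}$ by Proposition~\ref{prop:jets}(i). So it is zero. By
\eqref{eq:exact}, the polynomials $z_0(t),\ldots,z_\ell(t)$ have no common root.
Since the coordinates $z_0,\ldots,z_\ell$ vanish on $D$, we obtain a morphism
\[
 \varphi=[z_0(t):\cdots:z_N(t)]:\A^1\longrightarrow X\setminus D,
 \qquad \varphi(0)=f(b).
\]
Suppose that $\varphi$ is constant. Then $z_i(t)=\lambda(t)z_i(0)$ for all $i$,
where $\lambda(t)$ is a polynomial without roots, hence a constant. So the
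$z_i(t)$ are constant, and by \eqref{eq:exact} so are the $w_i(t)$. This
contradicts Proposition~\ref{prop:jets}(i).

\smallskip\noindent\emph{Step 4: complete the curve.}
Extend $\varphi$ to $\PP^1$, and let $R$ be its image. Then $R$ passes through
$f(b)$, is not contained in $D$, and is rational by L\"uroth's theorem. The
extended map factors as $\nu\circ\psi$, where $\nu$ is the normalization of $R$
and $\psi:\PP^1\to\PP^1$ is surjective. As $\varphi(\A^1)$ misses $D$, we have
$\Supp(\nu^*D)\subset\{\psi(\infty)\}$.

Finally, $Z^\circ\to C\setminus D$ is dominant, so its image contains a dense
open subset $C^\circ$. Every point of $C^\circ$ occurs as $f(b)$ in Step~3.
\qed

\subsection{A bound for the degree}
The proof is effective. Like the bound in \cite{CT}, ours depends on the
embedding.

\begin{proposition}[Degree bound]
With $N$, $\Delta$, $a$ and $\delta$ as above, the curves in
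Theorem~\ref{thm:main} may be taken to satisfy
\[
 \cO_X(1)\cdot R\leq\bigl\lceil\Delta^{(N+1)a/\delta-1}\bigr\rceil.
\]
\end{proposition}

\begin{proof}
Let $e$ be the integer on the right. Then $k=\Delta e\geq\Delta^{(N+1)a/\delta}$,
and \eqref{eq:k} holds because $h_k>\log k$. The curve $R$ is parametrized by
polynomials of degree at most $e$.
\end{proof}

\end{document}
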